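\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\A}{\mathcal{A}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\RH}{\mathsf{RH}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\db}{\bar\partial}
\newcommand{\ab}{|\cdot|}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}

\title[A sharp threshold for tautological product cycles]{A sharp threshold for tautological product cycles\\ on the moduli space of abelian varieties}
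\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Canning, Oprea, and Pandharipande proved that the class of $\A_1\times\A_5$ in $\A_6$ is not tautological. We study all product loci $\A_{g_1}\times\cdots\times\A_{g_\ell}\to\A_g$ with $\ell\ge2$. Let $h$ be the largest of the $g_i$. We show that the class is not tautological, even in cohomology, if $h\geq5$ is odd and $g\leq 2h$, or if $h\geq 8$ is even and $g\leq 3h/2$. Both bounds are optimal: every other product with at least six factors is tautological in cohomology. The dependence on the parity of $h$ comes from the sign in the functional equation for cusp forms of weight $2h+2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Moduli of abelian varieties}
Let $\A_g=[\Sp_{2g}(\zz)\backslash\mathfrak H_g]$ be the moduli stack of complex principally polarized abelian varieties of dimension $g$. The Chern classes of the Hodge bundle generate van der Geer's tautological ring \cite{vdG},
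$$\R^*(\A_g)\subset\CH^*(\A_g)_\qq\,.$$
We write $\RH^*(\A_g)$ for its image in cohomology. A rational class lies in $\RH^*(\A_g)$ exactly when it is represented by an $\Sp_{2g}(\rr)$-invariant form on $\mathfrak H_g$.

\subsection{Product loci}
A partition $\mu=(g_1\geq\dots\geq g_\ell)$ of $g$ with $\ell\geq2$ determines a finite map
$$\A_\mu=\A_{g_1}\times\cdots\times\A_{g_\ell}\to\A_g$$
and a class $[\A_\mu]$ on $\A_g$. Canning, Oprea, and Pandharipande \cite{COP} proved that $[\A_1\times\A_5]$ is not tautological, even in cohomology, and predicted that $[\A_1\times\A_{g-1}]\notin\R^*(\A_g)$ for all $g\geq8$. Iribar L\'opez \cite{IL} confirmed the prediction for $g=12$ and even $g\geq16$. Both arguments use the Torelli map. The modularity theorem of Garc\'ia, Greer, and Iribar L\'opez \cite{GGI} and of Yao \cite{Yao} relates $[\A_1\times\A_{g-1}]$ to modular forms of weight $2g$.

\subsection{Main results}
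Throughout the paper,
$$h=g_1\,,\qquad k=g-h\,.$$
The behavior of $[\A_\mu]$ is governed by the condition
\begin{equation}\label{cond}
k\leq\begin{cases}h&\text{if $h$ is odd,}\\ h/2&\text{if $h$ is even.}\end{cases}
\end{equation}

\begin{thm}\label{A}
Suppose $h=5$ or $h\geq7$. If \eqref{cond} holds, then $[\A_\mu]\notin\RH^*(\A_g)$, and therefore $[\A_\mu]\notin\R^*(\A_g)$.
\end{thm}

The case $k=1$ is the non-vanishing predicted in \cite{COP}. In genus $7$, where $[\A_1\times\A_6]$ is tautological in cohomology \cite{GGI}, we find that $[\A_5\times\A_2]$ and $[\A_5\times\A_1\times\A_1]$ are not.

Our main result is a complete classification when there are at least six factors.

\begin{thm}\label{B}
Suppose $\ell\geq6$. Then $[\A_\mu]\notin\RH^*(\A_g)$ if and only if \eqref{cond} holds.
\end{thm}

The answer does not depend on how $k$ is distributed among the smaller factors. For example, $[\A_{11}\times\A_1^k]$ is non-tautological in cohomology exactly for $1\leq k\leq11$, while $[\A_{12}\times\A_1^k]$ is non-tautological in cohomology exactly for $1\le k\leq6$.

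The non-tautological part of $[\A_\mu]$ is detected by automorphic forms with parameter
$$f[2k]\boxplus[2h-2k+1]\,,$$
where $f$ is a cusp form of weight $2h+2$. When $h/2<k\leq h$, such forms carry classes of Hodge type $(n,n)$ only if the root number $(-1)^{h+1}$ of $f$ is $+1$.

The proof of Theorem \ref{B} uses Arthur's classification \cite{Ar2}, and inherits its dependence on the stabilization of the twisted trace formula. The proof of Theorem \ref{A} does not. Two questions are not settled here: the products with at most five factors outside the range of Theorem \ref{A}, and whether the classes which are tautological in cohomology by Theorem \ref{B} are also tautological in Chow.

\subsection{Related work}
Arthur's classification was applied to the intersection cohomology of the Satake compactification of $\A_g$ by Ta\"ibi \cite[Appendix]{HT}, see also \cite{CPT}. Periods of automorphic forms over $\Sp_{2k}\times\Sp_{2h}$ have been studied in \cite{AGR,GRS,LO,FGO}. Regularizing a divergent integral by an operator which kills the growing terms is an idea of Kudla and Rallis \cite{KR}. Proposition \ref{kill} extends the argument by which Rohlfs and Speh \cite{RS} show that residual classes of top degree vanish. The test on tangent spaces in Section \ref{tangent} is in the spirit of \cite{CV}, and quadrics through general linear spaces were studied in \cite{CCG}.

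\subsection{Plan of the paper}
Section \ref{forms} collects background. Theorem \ref{A} is proven in Section \ref{nonvan}. In Section \ref{tangent}, we bound the types of forms which can restrict nontrivially to $\A_\mu$. Theorem \ref{B} is proven in Section \ref{van}.

\section{Differential forms on $\A_g$}\label{forms}

\subsection{Overview}
We recall a refinement of the Hodge type, the shape of harmonic forms, and two facts from Hodge theory. We also prove a $p$-adic lemma used in both theorems. Parabolic induction is normalized, $\det W$ denotes a generator of the top exterior power of $W$, and $D=\dim\A_\mu$.

\subsection{Types}
Let $G=\Sp_{2g}$, $K=U(g)$, and $T=\cc^g$. The complexified Cartan decomposition is $\fg=\fk\oplus\fp$, where $\fp=\fp^+\oplus\fp^-$ and $\fp^+=\Sym^2T$. Differential forms on $\A_g$ are $K$-maps from $\wedge\fp$ to functions on $G(\zz)\backslash G(\rr)$.

We identify a strict partition $\nu=(\nu_1>\nu_2>\cdots)$ with its set of parts. Given a basis $x_1,\dots,x_g$ of $T$, a subset $\nu\subset\{1,\dots,g\}$, and integers $a,b\ge0$ with $a+b\leq g$, set
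$$W_\nu=\langle x_ix_j: i\leq j<i+\nu_i\rangle\,,\qquad W_{a,b}=\langle x_ix_j:i\leq a,\ j\leq g-b\rangle\,.$$
By \cite{Ko}, $\wedge\fp^+$ is the sum of the distinct irreducible $\GL(T)$-modules $S_\nu$ generated by $\det W_\nu$. A form has \emph{type} $(\nu,\nu')$ if it is supported on $S_\nu\otimes\overline{S_{\nu'}}$. The operator $\db$ preserves the \emph{holomorphic type} $\nu$.

\subsection{Harmonic forms}\label{harm}
Let $X\in\fk$ act on $T$ as a Hermitian operator. Let $c_1>c_2>\cdots$ be the absolute values of its nonzero eigenvalues, and let $p_j,q_j,m$ be the multiplicities of $c_j,-c_j,0$. The centralizer of $X$ in $G(\rr)$ is
$$L=\prod_jU(p_j,q_j)\times\Sp_{2m}(\rr)\,.$$
Let $\fu\subset\fg$ be the sum of the positive eigenspaces of $X$. Vogan and Zuckerman \cite{VZ} attach to $X$ a representation $A_X$. Its minimal $K$-type $V$ has a highest weight vector $v_X$ with the same weight as $\det(\fu\cap\fp)$. The space $\Hom_K(\wedge\fp,A_X)$ consists of the maps $\omega_\zeta:\wedge\fp\to V$ defined by
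\begin{equation}\label{omega}
\langle\omega_\zeta(\xi),v_X\rangle=\langle\xi,\det(\fu\cap\fp)\wedge\zeta\rangle\,,\qquad\zeta\in\big(\wedge(\fl\cap\fp)\big)^{L\cap K}\,.
\end{equation}
If $V$ is realized by square-integrable automorphic forms with the infinitesimal character of the trivial representation, then $\omega_\zeta$ is closed and harmonic by Kuga's lemma \cite[Chapter II]{BW}.

The irreducible $L\cap K$-summands of $\wedge(\fl\cap\fp^+)$ are indexed by Young diagrams $\alpha_j$ in $p_j\times q_j$ rectangles together with a strict partition $\beta\subset\{1,\dots,m\}$. Each summand gives an invariant
$$\zeta(\alpha,\beta)=\sum\theta\wedge\bar\theta\,,$$
where $\theta$ runs over an orthonormal basis. These invariants form a basis, and $\zeta$ will always be one of them. Then $\omega_\zeta$ has a single type $(\nu,\nu')$. If $x_1,\dots,x_g$ is an eigenbasis in decreasing order, $W_\nu$ is obtained by adding the diagrams $\alpha_j$ and $\beta$ to $\fu\cap\fp^+$. The same rule for $-X$ and the transposed $\alpha_j$ gives $\nu'$. In particular, $\nu$ determines $\zeta$, and $\beta\subset\nu$. With
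$$a_j=p_1+\dots+p_j\,,\qquad b_j=q_1+\dots+q_j\,,$$
we have
\begin{equation}\label{prefix}
W_{a_j,b_j}\subset W_\nu\,,\qquad\text{and}\qquad W_{a_{j-1}+1,b_{j-1}}\subset W_\nu\ \text{ if $\alpha_j$ has a full row.}
\end{equation}
The same holds for $\nu'$ after exchanging $a$ with $b$ and rows with columns.

\subsection{Hodge theory}
A form is \emph{rapid} if its coefficients and all their derivatives are rapidly decreasing. We use the following results of Harris and Zucker \cite{Ha,HZ2,HZ3}, valid at every level.
\begin{enumerate}
\item[(H1)] The complex of rapid forms computes $H_c^*$ with its Hodge filtration, and its Hodge spectral sequence degenerates at $E_1$.
\item[(H2)] The square-integrable harmonic $n$-forms map onto the lowest weight part $W_nH^n$, compatibly with Hodge types and Hecke operators.
\end{enumerate}
By (H2), there is a square-integrable harmonic $(D,D)$-form $\eta$ satisfying
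\begin{equation}\label{eta}
\int_{\A_\mu}\gamma=(\gamma,\eta)
\end{equation}
for all closed rapid forms $\gamma$. The class $[\A_\mu]$ is tautological in cohomology if and only if $\eta$ can be chosen invariant. By (H1), every $\db$-closed rapid $(D,D)$-form is the $(D,D)$-part of a closed rapid form, so \eqref{eta} holds for these forms as well.

\subsection{Restriction at a finite prime}
We identify the spherical Hecke algebra of $\Sp_{2n}(\qq_p)$ with the symmetric polynomials in $t_1+t_1^{-1},\dots,t_n+t_n^{-1}$. For $c\in\cc^\times$, let
$$z_{n,c}=\prod_{i=1}^n(t_i+t_i^{-1}-c-c^{-1})\,.$$

\begin{lem}\label{string}
Let $g=g'+g''$ and $2g''<d\le g$. Let $\chi$ be an unramified character of $\qq_p^\times$, and let $\pi$ be a subquotient of $\Ind(\chi\circ\det_d\otimes\,\sigma)$ for a smooth representation $\sigma$ of $\Sp_{2g-2d}(\qq_p)$. Put $c=\chi(p)\,p^{(d-1)/2-g''}$. Then $(z_{g',c})^{g'}$ annihilates the $\Sp_{2g'}(\zz_p)$-invariants of $\pi$.
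\end{lem}

\begin{proof}
An isotropic $d$-plane $U\subset\qq_p^{2g}$ meets $\qq_p^{2g'}$ in a subspace $U_0$ of dimension $n$, where $1\leq n\leq g'$. Filter the induced representation by $n$. Each graded piece is induced to $\Sp_{2g'}$ from the stabilizer of $U_0$. The subgroup $\GL(U_0)$ and the unipotent radical act trivially on $U_0^\perp/U_0$. They therefore fix every isotropic $U\supset U_0$ and act trivially on $U^\perp/U$. So on the inducing module, the unipotent radical acts trivially and $\GL(U_0)$ acts by a character. After normalization, this character is $\chi(\det)|\det|^{g''-(d-1)/2+(n-1)/2}$, which has $c$ among its Satake parameters. Hence $z_{g',c}$ kills the invariants of each graded piece.
\end{proof}

\section{Non-tautological products}\label{nonvan}

\subsection{Overview}
We prove Theorem \ref{A}. We construct a harmonic form from a residue of an Eisenstein series, modify it to a rapid form, and compute the integral over $\A_\mu$.

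Let $m=h-k$, so that $g=2k+m$. We write $\Lambda$ for completed $L$-functions, with center $\frac12$. There is a cuspidal eigenform $f$ of level one and weight $2h+2$ with
\begin{equation}\label{Lnz}
\Lambda(n+\tfrac12,f)\neq0\qquad\text{for all integers }-m\leq n<k-m\,.
\end{equation}
Indeed, cusp forms of this weight exist, and only $n=0$ can cause a problem. This value occurs only if $k>m$, and then $h$ is odd by \eqref{cond}. The form $\Delta E_4^{(h-5)/2}$ is positive on the imaginary axis, so one of its eigencomponents has nonzero central value.

\subsection{A residual representation}
Let $H=\Sp_{2h}\times\Sp_{2k}\subset G$, with standard isotropic vectors $e'_1,\dots,e'_h$ and $e''_1,\dots,e''_k$. Let $Q$ be the parabolic subgroup with Levi factor $\GL_2^k\times\Sp_{2m}$ whose $n$-th block acts on $\langle e''_n,e'_n\rangle$. Let $X$ be the Hermitian generator of the diagonal $\mathrm{SO}(2)\subset\GL_2^k$. Then $L=U(k,k)\times\Sp_{2m}(\rr)$, and $V$ has highest weight
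$$\big((h+1)^k,\,0^m,\,(-h-1)^k\big)\,.$$

A \emph{shuffle} will mean an order-preserving interleaving of the two sequences
$$\big(f\ab^{\frac12-k},f\ab^{\frac32-k},\dots,f\ab^{-\frac12}\big)\,,\qquad\big(\ab^{-m},\dots,\ab^{-1}\big)\,.$$
For $I\subset\{1,\dots,g\}$, let $P_I=M_IN_I$ be the standard parabolic subgroup fixing isotropic subspaces of the dimensions in $I$. Let $\J_I$ be the space of level one automorphic forms on $N_I(\mathbb A)M_I(\qq)\backslash G(\mathbb A)$ whose cuspidal constant terms all lie in the sum of the representations induced from shuffles. The constant terms along the maximal parabolic subgroups $P_r$ give commuting maps $\mathsf c_r:\J_I\to\J_{I\cup\{r\}}$. For $r\in I$, the space $\J_I$ splits according to the \emph{label} $(i,j)$ at $r$, where $\GL_r$ receives $i$ copies of $f$ and $j$ characters, and $r=2i+j$.

\begin{prop}\label{res}
There is a $K$-embedding $v\mapsto\varphi_v$ of $V$ in $\J_\emptyset$ for which the shuffle with all copies of $f$ first has a nonzero coefficient.
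\end{prop}

\begin{proof}
The largest eigenvalue of $X$ on $V$ is $k(2h+2)$, attained only on $\cc v_X$. The $\mathrm{SO}(2)$-weights of $f_\infty$ have absolute value at least $2h+2$. So $V$ occurs exactly once, as the minimal $K$-type, in every representation induced from $k$ twists of $f_\infty$ and $m$ characters $\ab^t$. It also occurs once in
$$\Ind_Q^G\big(f\ab^{s_1}\otimes\dots\otimes f\ab^{s_k}\otimes1\big)\,.$$
Let $E(v,s)$ be the resulting level one Eisenstein series.

By \cite[II.1.7]{MW}, its cuspidal constant terms are indexed by a signed permutation $w$ of the $s_n$ and an interleaving with $(\ab^{-m},\dots,\ab^{-1})$. Factor the intertwining operators into operators of rank one. On a minimal $K$-type, a normalized operator of rank one is holomorphic and nonzero in the closed right half-plane \cite{Ar1,Vo}, hence everywhere by the functional equation. Up to an entire function without zeros, each coefficient is therefore a product of factors
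$$\frac{\Lambda(s_n\pm s_{n'},f\times f)}{\Lambda(s_n\pm s_{n'}+1,f\times f)}\quad(n<n')\,,\qquad\frac{\Lambda(2s_n)}{\Lambda(2s_n+1)}\,,$$
one for each inversion of $w$, and of one telescoped factor $\Lambda(s_n+c,f)/\Lambda(s_n+m+1,f)$ for each $n$, with $-m\leq c\leq m+1$.

Near $s=(k-\frac12,\dots,\frac12)$, the only singularities are simple poles along $s_n-s_{n+1}=1$ and $s_k=\frac12$. By \cite[I.4.10]{MW},
$$(s_k-\tfrac12)\prod_{n<k}(s_n-s_{n+1}-1)\cdot E(v,s)$$
is holomorphic there. Let $\varphi_v$ be its value. A term survives only if $w$ inverts all simple roots, so $w=-1$ and $\varphi_v\in\J_\emptyset$. The term with all copies of $f$ first has $c=-m$ for every $n$, and is nonzero by \eqref{Lnz}.
\end{proof}

All exponents are negative, so $\varphi_v$ is square-integrable \cite[I.4.11]{MW}. The infinitesimal character of $f\ab^s$ is $s\pm(h+\frac12)$, so that of $\varphi_v$ is $(g,\dots,1)$. We obtain closed forms $\omega_\zeta$ with coefficients in $\J_\emptyset$.

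\subsection{Rapid representatives}

\begin{lem}\label{acyc}
Suppose $\{1,\dots,m\}\cup\{g\}\subset\nu$ and $I\neq\emptyset$. The $\db$-complex of forms of holomorphic type $\nu$ with coefficients in $\J_I$ is exact.
\end{lem}

\begin{proof}
Let $r=\min I$. Then $\J_I$ is a finite sum of modules $\Ind_{P_r}^G\sigma$, one for each label $(i,j)$. The infinitesimal character of $\mathfrak{gl}_r$ on $\sigma$ contains $-g$ if $i>0$, and $-m$ if $j>0$.

The algebra $\fk\oplus\fp^-$ is the stabilizer of a Lagrangian $\mathsf F$, and our complex is
$$C^*\big(\fk\oplus\fp^-,K;\Ind\sigma\otimes S_\nu^*\big)=C^*\big(\mathfrak s,K\cap M_r;\sigma\delta_{P_r}^{1/2}\otimes S_\nu^*\big)\,,\qquad\mathfrak s=\operatorname{Lie}P_r\cap(\fk\oplus\fp^-)\,.$$
The ideal $\mathfrak v=\mathfrak s\cap\operatorname{Lie}N_r$ acts trivially on $\sigma$, and acts on $S_\nu^*$ as the nilradical of a maximal parabolic subalgebra of $\mathfrak{gl}(\mathsf F)$ (it is zero if $r=g$). The quotient $\mathfrak s/\mathfrak v$ has $\mathfrak{gl}_r$ as a direct factor.

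The highest weight of $S_\nu^*\subset\wedge\Sym^2\mathsf F$, shifted by $(-1,\dots,-g)$, has the set of entries
$$\Sigma=\{n:n\in\nu\}\cup\{-n:1\le n\le g,\ n\notin\nu\}\,.$$
By Kostant's theorem \cite{Ko}, the infinitesimal characters of $\mathfrak{gl}_r$ on the dual of $H^*(\mathfrak v,S_\nu^*)$ are the $r$-element subsets of $\Sigma$, translated by $g-\frac{r-1}2$. This translation is the one produced by $\delta_{P_r}^{1/2}$. Since $\Sigma$ contains neither $-g$ nor $-m$, the Hochschild--Serre spectral sequence and Wigner's lemma give the result.
\end{proof}

Let $u_1,\dots,u_g$ be the torus coordinates on a Siegel set, let $u_{g+1}=1$, and let $y_r=\log(u_r/u_{r+1})$. The $y_r$ are defined on $\A_g$ up to bounded error. For large $C$, the sets
$$U_r=\{y_r>C+\tfrac14\max_ny_n\}$$
cover the complement of a compact set. By reduction theory, elements of $\J_I$ are defined over $U_I=\bigcap_{r\in I}U_r$. The difference $\phi-\mathsf c_r\phi$ is rapid on $U_r$ by \cite[I.2.10]{MW}.

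Let $\omega=\omega_\zeta$ have holomorphic type as in Lemma \ref{acyc}. Starting with $\kappa_\emptyset=\omega$, we can solve successively
$$\db\kappa_I=\sum_{r\in I}\pm\,\mathsf c_r\kappa_{I\smallsetminus\{r\}}\,,$$
with \v Cech signs, for forms $\kappa_I$ with coefficients in $\J_I$. Modulo rapid forms, $(\kappa_I)_{I\neq\emptyset}$ is a primitive of $\omega$ in the \v Cech--Dolbeault complex of the cover.

Choose a partition of unity near infinity, with bounded derivatives, subordinate to the smaller sets $\{y_r>2C+\frac12\max y_n\}$. The collating formula \cite[Proposition 9.5]{BT} gives a global form
$$\kappa=\sum_{I\neq\emptyset}\rho_I\wedge\kappa_I\,,$$
where $\rho_I$ is built from the partition of unity and is supported in $U_I$, such that
$$\widetilde\omega=\omega-\db\kappa$$
is rapid. A change of the partition of unity changes $\kappa$ by a rapid form plus a $\db$-exact form.

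The forms $\kappa$ and $\db\kappa$ are square-integrable because all exponents are negative. Also, $\omega$ is pointwise orthogonal to invariant forms because $V$ is nontrivial. Stokes' theorem for complete metrics gives
\begin{equation}\label{orth}
(\widetilde\omega,\eta)=0\qquad\text{for every invariant form }\eta\,.
\end{equation}

\subsection{Regularization}
The integral of $\omega$ over $\A_\mu$ need not converge. Fix a prime $p$, and let $f_p$ be induced from $\chi\otimes\chi^{-1}$, with $\chi$ unitary. Let $z$ be the Hecke operator on $\A_h$ given by
$$z=\text{const}\cdot\prod_{n=1}^k\big(z_{h,\,\chi(p)p^{n-1/2}}\big)^g\,.$$
The Satake parameters of the trivial representation are integral powers of $p$, so we can choose the constant to make $z\cdot1=1$.

Let $u'_n$ and $u''_n$ be the torus coordinates on Siegel sets of $\Sp_{2h}$ and $\Sp_{2k}$. Cut the Siegel set of $H$ into chambers according to how the two sequences interleave. After a permutation of the basis, each chamber lies in a Siegel set of $G$. Write $r=r'+r''$, where $r'$ of the first $r$ coordinates belong to $\Sp_{2h}$. The invariant measure on $\A_h$ has density $\delta^{-1}$, where
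$$\delta=\exp\sum_rr'(2h-r'+1)\,y_r\,.$$

\begin{lem}\label{bound}
For $\phi\in\J_I$, we have $|z\phi|\ll\delta\cdot\exp\big(-\sum_{r:\,r'\neq r''}y_r\big)$ on each chamber. Where the $u''_n$ are bounded, the same estimate holds for $\phi$.
\end{lem}

\begin{proof}
Write $\phi=\sum_J\prod_{r\in J}\mathsf c_r\prod_{r\notin J}(1-\mathsf c_r)\phi$, and split each term according to its labels at $r\in J$. Each piece $\phi_1$, and likewise $z\phi_1$, decreases rapidly in the $y_r$ with $r\notin J$ \cite[I.2.12]{MW}. If the label at $r\in J$ is $(i,j)$, the dependence on $y_r$ is through $e^{wy_r}$, where
\begin{align*}
w&=rg-\tbinom r2-(2ki-i^2)-\big(mj-\tbinom j2\big)\\
&=(i+j)(2h-i-j+1)-j(2m-j+1)\,.
\end{align*}
If $r''\leq i$, then $r'\geq i+j$, so $w\leq r'(2h-r'+1)$, with equality only when $j=0$ and $r'=r''$. This proves the second assertion, since there the unbounded $y_r$ have $r''=0$.

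It remains to show that
\begin{equation}\label{zkill}
z\phi_1|_{H(\rr)}=0\qquad\text{if }r''>i\text{ for some }r\in J\,.
\end{equation}
Under $\Sp_{2g-2r}(\qq_p)$, the cuspidal constant terms of $\phi_1$ are spherical vectors in principal series given by the tails of shuffles. Exchanging an integral exponent with an adjacent half-integral one is an isomorphism, so we may put the exponents in antidominant order. The spherical vector then generates the irreducible spherical representation, which is a subquotient of $\Ind(\chi\circ\det_{2k-2i}\otimes\,1)$.

The restriction of $\phi_1$ to $\Sp_{2h}$ is left invariant under the unipotent radical of the parabolic subgroup with Levi factor $\GL_{r'}\times\Sp_{2h-2r'}$. So $z$ acts through its image in the Hecke algebra of this Levi factor. Since $2k-2i>2(k-r'')$, Lemma \ref{string} applies with $g'=h-r'$, $g''=k-r''$, and $c=\chi(p)p^{r''-i-1/2}$. The image of $z$ is divisible by $(z_{g',c})^{g'}$, which proves \eqref{zkill}.
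\end{proof}

Up to a bounded error, the sum $\sum_{r'\neq r''}y_r$ is at least a positive multiple of
\begin{equation}\label{dom}
\sum_{n\leq k}|\log(u''_n/u'_n)|+\sum_{n>k}\log u'_n\,.
\end{equation}
So the integral over $\A_h$ of the bound in Lemma \ref{bound} is bounded on $\A_k$, and the bound is integrable over $\A_\mu$.

On $\A_h\times\A_k$, put $\kappa^z=\sum\rho_I\wedge z\kappa_I$. The correspondences in $z$ change the $y_r$ by a bounded amount. For large $C$, they therefore carry our partition of unity to other partitions of unity subordinate to the cover $(U_r)$. Hence $z\kappa-\kappa^z$ is a rapid form plus a $\db$-exact form. Since $\kappa^z$ and $\db\kappa^z$ are integrable over $\A_\mu$, Stokes' theorem gives
\begin{equation}\label{reg}
\int_{\A_\mu}\widetilde\omega=\int_{\A_\mu}z\widetilde\omega=\int_{\A_\mu}(z\omega-\db\kappa^z)=\int_{\A_\mu}z\omega\,.
\end{equation}

\subsection{The period}
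Write $T=T'\oplus T''$, with dimensions $h$ and $k$. For a subspace $Y\subset\Sym^2T''$, let $\xi_Y\in\wedge\fp$ be the product of $\det(\Sym^2T'\oplus Y)$ and its conjugate. From now on, $\beta=(m,\dots,1)$ and $\omega_\alpha=\omega_{\zeta(\alpha,\beta)}$.

\begin{lem}\label{lin}
The vector $v_0=\omega_\emptyset(\xi_0)$ spans $V^{U(h)}$ and satisfies $\langle v_0,v_X\rangle\neq0$. Let $Y$ be the tangent space of $\A_{g_2}\times\dots\times\A_{g_\ell}$. There is a diagram $\alpha$ with a full row for which $\omega_\alpha(\xi_Y)$ is a nonzero multiple of $v_0$.
\end{lem}

\begin{proof}
In a Gelfand--Tsetlin pattern from the highest weight of $V$ down to $0^h$, each of the $k$ steps must remove one positive and one negative entry. The pattern is thus unique, and $\dim V^{U(h)}=1$. All vectors $\omega_\alpha(\xi_Y)$ lie on this line.

Let $x\mapsto x'$ be the isometric embedding $T''\to T'$ taking $e''_n$ to $e'_n$. The eigenspaces of $X$ are $T_\pm=\{x\pm ix'\}$ and $T_0\subset T'$. Both $\Sym^2(T_+\oplus T_0)$ and $\Sym^2(T_-\oplus T_0)$ project isomorphically to $\Sym^2T'$. Modulo either of these spaces, $(x+ix')(y-iy')$ is congruent to an element whose projection to $\Sym^2T'\oplus\Sym^2T''$ is $2xy$. Let
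$$\mathsf s:T_+\otimes T_-\cong T''\otimes T''\to Y$$
be symmetrization followed by orthogonal projection. For $|\alpha|=\dim Y$, formula \eqref{omega} gives
$$\langle\omega_\alpha(\xi_Y),v_X\rangle=c\sum_\theta|(\wedge\mathsf s)(\theta)|^2\,,\qquad c\neq0\,,$$
where $\theta$ runs over an orthonormal basis of the summand $\alpha$ of $\wedge(T_+\otimes T_-)$. Taking $Y=0$ proves the first claim.

For the second, choose $x\in T''$ with a nonzero component in each of the $\ell-1$ blocks. Then $\mathsf s$ is injective on $x\otimes T_-$. Extend $x\otimes T_-$ to a subspace $W$ mapping isomorphically to $Y$. The vector $\det W$ lies in the ideal generated by $\Sym^kT_+\otimes\wedge^kT_-$, and all summands of this ideal have a full row.
\end{proof}

\begin{lem}\label{period}
The function $\Pi=\int_{\A_h}\varphi_{v_0}$ on $\A_k$ is a nonzero constant.
\end{lem}

\begin{proof}
Up to a scalar, $\Pi$ is the fiber integral of the closed form $\omega_\emptyset$ along $\A_h\times\A_k\to\A_k$. By the second part of Lemma \ref{bound}, all coefficients of $\omega_\emptyset$ and their derivatives are integrable on the fibers, locally uniformly. So $\Pi$ is constant by Stokes' theorem.

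We evaluate $\Pi=\int_{\A_h}z\varphi_{v_0}$ at $u''_n=t^{k+1-n}$ and let $t\to\infty$. By Lemma \ref{bound}, the region where \eqref{dom} is large contributes little, uniformly in $t$. Where \eqref{dom} is bounded, $y_2,y_4,\dots,y_{2k}$ grow like $\log t$. There $\A_h$ agrees with the quotient of $\mathfrak H_h$ by $Q\cap\Sp_{2h}(\zz)$, and we may replace $\varphi_{v_0}$ by its constant term along $Q$. By \eqref{zkill}, the operator $z$ kills every component of this constant term except the one, $\varphi^\circ$, with all copies of $f$ first. The function $\delta^{-1}z\varphi^\circ$ is unchanged when $u'_n$ and $u''_n$ are scaled together. Therefore
$$\Pi=\int_{(Q\cap\Sp_{2h}(\zz))\backslash\mathfrak H_h}z\varphi^\circ=\int_{(Q\cap\Sp_{2h}(\zz))\backslash\mathfrak H_h}\varphi^\circ\,.$$

On the Levi factor of $Q$, the function $\varphi^\circ$ is given by a nonzero map $V\to f_\infty^{\otimes k}$, by Proposition \ref{res}. This map factors through the $2^k$ lines of weight $(\pm(2h+2),\dots,\pm(2h+2))$. These lines are permuted transitively by the diagonal sign matrices in $\Sp_{2h}(\zz)$, which fix $v_0$ and commute with the torus. So they contribute equally on the torus. With $x_n=u''_n/u'_n$, we find
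$$\varphi^\circ=c\,\langle v_0,v_X\rangle\prod_{n=1}^k(u'_nu''_n)^{h-n+1}\,x_n^{h+1}f(ix_n)\,,\qquad c\neq0\,.$$
The measure contributes $\prod_{n\le k}(u'_n)^{-2(h-n+1)}$. Hence $\Pi$ is a nonzero multiple of
$$\operatorname{vol}(\A_m)\prod_{n=1}^k\int_0^\infty f(ix)\,x^{2h+2-n}\,\frac{dx}{x}\,.$$
Since $2h+2-n\geq h+2$, each factor is a nonzero multiple of an absolutely convergent Euler product.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Take $\omega=\omega_\alpha$ as in Lemma \ref{lin}. Its holomorphic type contains $g$ and $1,\dots,m$, so the rapid $\db$-closed $(D,D)$-form $\widetilde\omega$ is defined. By \eqref{reg} and Lemmas \ref{lin} and \ref{period}, there is a constant $c\ne0$ with
$$\int_{\A_\mu}\widetilde\omega=c\cdot\Pi\cdot\operatorname{vol}(\A_{g_2}\times\dots\times\A_{g_\ell})\neq0\,.$$
By \eqref{orth}, the form $\eta$ in \eqref{eta} cannot be invariant. \qed

\section{Tangent spaces of product loci}\label{tangent}

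\subsection{Overview}
Write $T=T_1\oplus\dots\oplus T_\ell$ according to $\mu$. A strict partition $\nu$ of $D$ is \emph{admissible} if the projection
$$W_\nu\to\bigoplus_i\Sym^2T_i$$
is injective for a general basis of $T$. If $\nu$ is not admissible, then $S_\nu$ is orthogonal to $\det(\bigoplus\Sym^2T_i)$, and every form of holomorphic type $\nu$ restricts to zero on $\A_\mu$. We show that few types are admissible when $\ell$ is large.

\subsection{Quadrics}

\begin{lem}\label{quad}
Consider nonzero subspaces of $\cc^n$, $n\geq2$, of dimensions $n_1\geq\dots\geq n_N$.
\begin{enumerate}
\item[\textnormal{(i)}] If $n_1\leq n-1$ and $\sum n_i\leq2n-2$, a nonzero quadratic form vanishes on all of them. If moreover $\sum n_i\leq2n-3$, there are two independent such forms.
\item[\textnormal{(ii)}] If $n_1\leq n-2$, $\sum n_i=2n$, and $N\geq7$, a nonzero quadratic form vanishes on all of them.
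\end{enumerate}
\end{lem}

\begin{proof}
The second claim of (i) follows from the first by adding a line on which a first quadratic form does not vanish. For the first claim, add lines to arrange $\sum n_i=2n-2$.

Suppose $n_1+n_2>n$. Divide by a line common to the first two subspaces, and enlarge the images of the others to their original dimensions. This lowers $n,n_1,n_2$ by one. The hypotheses persist, because $n_3\leq n-3$ in (i) and $n_3\leq n-5$ in (ii). By induction, we may assume $n_1+n_2\leq n$.

Let $c=\min(n-n_1,n/2)$, so that $n_1\leq n-c$ and $n_i\leq c$ for $i\geq2$. In case (i), $c\geq1$ and
$$\sum n_i^2\leq c(2n-2)+(n-c)(n-2c)=n^2-n-(c-1)(n-2c)\,.$$
In case (ii), $c\geq2$ and
$$\sum n_i(n_i-1)\leq c(2n-7)+(n-c-1)(n-2c)=n^2-3n-c-(c-2)(n-2c)\,.$$
In both cases, the number $\sum\binom{n_i+1}2$ of linear conditions is less than $\binom{n+1}2$.
\end{proof}

\subsection{Admissible types}

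\begin{prop}\label{adm}
Suppose $\ell\geq5$. Let $\nu$ be admissible with $W_{a,b}\subset W_\nu$ and $a\geq\max(b,2)$.
\begin{enumerate}
\item[\textnormal{(i)}] If $a\geq b+2$, then $b\geq k$.
\item[\textnormal{(ii)}] If $\nu_1\geq g-1$, then $b\geq k$.
\item[\textnormal{(iii)}] If $\ell\geq6$, then $b\geq k-1$ or $a=b=g/2$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $n=g-b$. The kernel of $W_{a,b}\to\bigoplus\Sym^2T_i$ consists of the quadratic forms on $\langle x_1,\dots,x_n\rangle^*$ which vanish on $\ell+1$ subspaces of dimensions at most
$$g_1,\ \dots,\ g_\ell,\ n-a\,.$$
These numbers add up to $2n-(a-b)$. If $b\leq k-1$, they are all at most $n-1$, so (i) follows from Lemma \ref{quad}(i). If $b\leq k-2$, they are all at most $n-2$. After adding $a-b$ lines, we have at least $\ell+1$ nonzero subspaces unless $a=b=g/2$. So (iii) follows from Lemma \ref{quad}(ii).

For (ii), let $\bar x_i\neq0$ be the component of $x_1$ in $T_i$. The space $x_1T$ maps isomorphically to $\bigoplus\bar x_iT_i$, and $W_\nu$ contains a hyperplane of $x_1T$. Therefore the map
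$$\langle x_ix_j:2\leq i\leq a,\ 2\leq j\leq n\rangle\to\bigoplus_i\Sym^2(T_i/\bar x_i)$$
has a kernel of dimension at most one. The kernel consists of the quadratic forms on $\cc^{n-1}$ vanishing on subspaces of dimensions at most $g_1-1,\dots,g_\ell-1,n-a$. These numbers add up to at most $2(n-1)-3$. If $b\leq k-1$, the subspaces are proper, contradicting Lemma \ref{quad}(i).
\end{proof}

We record a consequence of (i) and (ii). If $\ell\geq5$, $\nu$ is admissible, $W_{a,b}\subset W_\nu$, and $a+b\geq2k-2$, then
\begin{equation}\label{star}
b\geq k-1\,,\qquad\text{and}\qquad b\geq k\ \text{ if }\nu_1\geq g-1\,.
\end{equation}
For $a<b$, both inequalities are automatic.

\section{Products with many factors}\label{van}

\subsection{Overview}
We prove Theorem \ref{B}. If $\ell\geq6$ and \eqref{cond} holds, then $k\geq5$, so $h=5$ or $h\geq7$, and Theorem \ref{A} applies. For the converse, we determine which automorphic representations can contribute to $[\A_\mu]$.

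\subsection{Arthur parameters}
We use the following consequences of \cite{Ar2,AMR}, see \cite[Section 2]{At}, \cite[Chapter 8]{CL}, and \cite[Appendix]{HT}. The square-integrable harmonic forms on $\A_g$ decompose into Hecke eigenspaces indexed by parameters
$$\psi=\tau_1[d_1]\boxplus\tau_2[d_2]\boxplus\cdots\,.$$
Each $\tau_i$ is a self-dual, everywhere unramified, tempered cuspidal representation of a general linear group, and is symplectic exactly when $d_i$ is even. If $\dim\tau_i=1$, then $\tau_i$ is trivial and is omitted from the notation. If $\dim\tau_i=2$, then $\tau_i$ is given by an eigenform and $d_i$ is even.

The set $\{-g,\dots,g\}$ is the disjoint union of the \emph{strings} of $d_i$ consecutive integers centered at the entries of the infinitesimal character of $\tau_i$. For an eigenform of weight $w$, the centers are $\pm\frac{w-1}2$. Exactly one $\tau_i$ has odd dimension, and it owns the middle string $\{-m,\dots,m\}$. List the positive strings in decreasing order.

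At a prime $p$, the representations of level one with parameter $\psi$ have the same spherical component $\pi_{\psi,p}$. It is a subquotient of a representation induced from the trivial representation of $\Sp_{2m}$ and one unitary character $\chi\circ\det_d$ for each positive string of length $d$. The components at infinity are among the $A_X$ for which $p_j+q_j$ is the length of the $j$-th string. Each occurs at most once. It occurs if and only if, for every $\tau_i$ of even dimension,
\begin{equation}\label{mult}
\prod_{\text{strings $j$ of }\tau_i}(-1)^{(p_j-q_j-\delta_j)/2}=\prod_{i'\neq i}\varepsilon(\tau_i\times\tau_{i'})^{\min(d_i,d_{i'})}\,.
\end{equation}
Here $\delta_j=0$ if $d_i$ is even, and otherwise $\delta_j=\pm1$ depends only on the parity of $a_{j-1}+b_{j-1}$. The same description holds for every regular integral infinitesimal character. The parameter $[2g+1]$ gives the invariant forms.

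We say that $\psi$ \emph{contributes to} $\mu$ if the $\psi$-component of the cohomology class $[\A_\mu]$ is nonzero. A square-integrable harmonic form is \emph{null} if it is orthogonal to all closed rapid forms.

\begin{lem}\label{contr}
Suppose $\psi$ contributes to $\mu$.
\begin{enumerate}
\item[\textnormal{(i)}] Some form $\omega_\zeta$ with parameter $\psi$ is not null and has both $\nu$ and $\nu'$ admissible.
\item[\textnormal{(ii)}] Let $\mu'$ be a partition of $g'$ formed by some of the parts of $\mu$, possibly only one. There is a parameter $\psi'$ contributing to $\mu'$ with $\Hom_{\Sp_{2g'}(\qq_p)}(\pi_{\psi,p},\pi_{\psi',p})\neq0$ for all $p$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By (H1), a null $(D,D)$-form is orthogonal to all $\db$-closed rapid $(D,D)$-forms. The converse holds by (H2), since a Borel--Moore class of Hodge type $(-D,-D)$ which annihilates $F^DH_c^{2D}$ is zero. So the space of null $(D,D)$-forms is graded by $\nu$, and by conjugation also by $\nu'$. By \eqref{eta}, the components of $\eta$ with $\nu$ not admissible are null, and the same follows for $\nu'$. The $\psi$-component of $\eta$ is not null, which gives the claim.

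(ii) Write $\A_\mu=\A_{\mu'}\times\A_{\mu''}$. Let $\mathsf P_g$ be the direct limit of $\bigoplus_n\operatorname{Gr}^W_nH^n_c$ over the covers of $\A_g$ of $p$-power level. It is a semisimple $G(\qq_p)$-module by (H2). Restriction to the product, followed by normalized integration over $\A_{\mu''}$, is an $\Sp_{2g'}(\qq_p)$-map $\mathsf P_g\to\mathsf P_{g'}$. Take a level one class with parameter $\psi$ and nonzero integral over $\A_\mu$. Its image has an eigencomponent with nonzero integral over $\A_{\mu'}$, and we let $\psi'$ be the parameter of this component. The two classes generate multiples of $\pi_{\psi,p}$ and $\pi_{\psi',p}$.
\end{proof}

\subsection{Null forms}

\begin{prop}\label{kill}
The form $\omega_\zeta$ with parameter $\psi$ is null in each of the following cases.
\begin{enumerate}
\item[\textnormal{(i)}] $\psi=f[2]\boxplus[2g-3]$, $g\geq5$, and $g-2\notin\beta$.
\item[\textnormal{(ii)}] The $j$-th string belongs to a block $f[d]$ with $f$ an eigenform and $d\geq6$, and all other blocks are $[2m+1]$ or have $d_i\leq2$. Moreover, $p_j,q_j\geq1$, the diagram $\alpha_j$ has no full row or column, and $L(\frac12,f)\neq0$ if $d=2m+2$.
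\end{enumerate}
\end{prop}

\begin{proof}
Let $\tau[d]$ be the block $[2g-3]$ in (i) and $f[d]$ in (ii), and put $s_0=\frac{d-1}2$. Let $\pi$ be the representation carrying $\omega_\zeta$, so $\pi_\infty=A_X$. Replace $\tau[d]$ by $\tau[d-2]$. Correspondingly, let $L^-$ be obtained from $L$ by replacing $\Sp_{2m}$ by $\Sp_{2m-2}$, or $U(p_j,q_j)$ by $U(p_j-1,q_j-1)$. The left side of \eqref{mult} is unchanged. An exponent on the right changes parity only if $d=2m+2$, and then $\varepsilon(f)=1$. So the new data define a discrete representation $\pi^-$ of level one.

Let $P=MN$ be the maximal parabolic subgroup with $M=\GL_{\dim\tau}\times\Sp_{2g-2\dim\tau}$, and let $E(s)$ be the Eisenstein series on the level one vectors of
$$I(s)=\Ind_P^G(\tau\ab^s\otimes\pi^-)\,.$$

\smallskip\noindent\emph{Step 1: $E(s)$ has a pole at $s_0$.} The finite part of the intertwining operator is
$$\frac{L(2s,\wedge^2\tau)}{L(2s+1,\wedge^2\tau)}\prod_{\tau'[d']}\frac{L(s-\frac{d'-1}2,\tau\times\tau')}{L(s+\frac{d'+1}2,\tau\times\tau')}\,,$$
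where the product is over the blocks of $\pi^-$. The block $\tau[d-2]$ gives a pole at $s_0$. Every other factor is an absolutely convergent Euler product, except possibly $L(s_0-m,f)$ in (ii). This is a critical value, and it is nonzero because it is central only if $d=2m+2$. The unnormalized archimedean operator is not the zero operator at any point. The other parts of the constant term along $P$ do not involve $\tau\ab^{-s_0}$, so they cannot cancel the pole.

\smallskip\noindent\emph{Step 2: the leading Laurent coefficient $R$ of $E(s)$ at $s_0$ has image $\pi$.} We claim that every entry $\rho\ab^e$ of a cuspidal exponent of $\pi^-$ has $e\leq\frac12$. By strong multiplicity one, $\rho$ belongs to a block $\rho[d']$ of $\pi^-$, and $|e|\leq\frac{d'-1}2$. So only $\rho=1$ and, in (ii), $\rho=f$ need attention. Apply the geometric lemma to the induced representation containing $\pi^-_p$. In a character of the Jacquet module, no positive integral exponent occurs, and an exponent $e\geq\frac32$ occurs at most once. An entry $f\ab^e$ would make it occur twice. This proves the claim.

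The cuspidal exponents of $E(s)$ arise by inserting $\tau\ab^{\pm s}$ into those of $\pi^-$. The terms with $+s$ involve only intertwining operators for general linear groups, at $s_0-e\geq2$, where these are holomorphic \cite{MW2}. So only terms with $-s_0$ occur in $R$, and $R$ is square-integrable by \cite[I.4.11]{MW}.

By \cite[Theorem 6.16]{VZ}, the Langlands data of $A_X$ consist of $\tau_\infty\ab^{s_0}$ and the data of $\pi^-_\infty$. The only entries with a larger exponent are, in (ii), the characters $\ab^n$ with $s_0<n\leq m$. These can be moved past $f_\infty\ab^{s_0}$: the induced representation of $\GL_3(\rr)$ is irreducible, since $n-s_0$ is less than the center of the $j$-th string. So $I(s_0)_\infty$ is a quotient of the standard module of $A_X$. It has $A_X$ as its only irreducible quotient and contains $V$ once. By multiplicity one, the image of $R$ is the level one part of $\pi$.

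\smallskip\noindent\emph{Step 3: $\omega_\zeta$ is coexact.} The metric identifies forms and the codifferential with relative Lie algebra chains and their boundary $\partial$. By \eqref{omega}, $\omega_\zeta$ becomes a multiple of
$$\det(\bar\fu\cap\fp)\wedge\zeta\otimes v_X\in(\wedge\fp\otimes A_X)_K\,.$$
Conjugate $X$ into $\operatorname{Lie}(K\cap M)$, so that $L\cap M$ is $\rr^\times\times L^-$ or $\cc^\times\times L^-$. Let $Z$ span the center of $\operatorname{Lie}M$, let $\fp_M$ be the noncompact part of the derived algebra, and let $\sigma=\tau_\infty\otimes\pi^-_\infty$. By Shapiro's lemma, the chain complex of $I(s)_\infty$ is
$$\big(\wedge(\cc Z\oplus\fp_M\oplus\fn)\otimes\sigma\ab^s\delta_P^{-1/2}\big)_{K\cap M}\,.$$

By \cite{Ko}, $\det(\bar\fu\cap\fn)$ generates an irreducible $M$-module $F$ of cycles in $\wedge\fn$. On the derived algebra, $\sigma$ is the unitary cohomological module attached to $X$ and $F$. By Kuga's lemma, all chains in $\wedge\fp_M\otimes F\otimes\sigma$ are cycles. The element $Z$ acts on $F$ by $\rho_P-\rho_{P\cap L}$, and $\rho_{P\cap L}$ corresponds to $s_0$. So such a chain $e$ satisfies
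$$\partial(Z\wedge e)=c\,(s-s_0)\,e\,,\qquad c\neq0\,.$$
Applying $E(s)$ and comparing Laurent coefficients shows that $R(e)$ is the codifferential of a form of moderate growth. Hence $R(e)$ is null.

By hypothesis, the diagrams defining $\zeta$ also define an invariant $\zeta^-$ for $L^-$. By Schur's lemma, the average of $\zeta^-$ over $L\cap K$ is a positive multiple of $\zeta$. Frobenius reciprocity gives a nonzero $K\cap M$-map $\sigma\to V$. The largest eigenvalue of $X$ on any $K\cap M$-type of $\sigma$ is at least its eigenvalue on $v_X$, and $v_X$ spans the top eigenspace of $V$. So some $v\in\sigma$ maps to $v_X$. For
$$e=\det(\bar\fu\cap\fn)\wedge\det(\bar\fu\cap\fp_M)\wedge\zeta^-\otimes v\,,$$
the form $R(e)$ is a nonzero multiple of $\omega_\zeta$.
\end{proof}

\subsection{Parameters with a long string}

\begin{prop}\label{long}
Suppose $\ell\geq5$, and let $\psi$ contribute to $\mu$. If $\psi$ has a positive string of length $d\geq2k-2$, then one of the following holds.
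\begin{enumerate}
\item[\textnormal{(S)}] $\psi=f[2k]\boxplus[2h-2k+1]$, the weight of $f$ is $2h+2$, and \eqref{cond} holds.
\item[\textnormal{(E)}] $h\in\{2k-4,2k-2\}$, $\psi$ contains $f[2k-2]\boxplus[2k-3]$, $L(\frac12,f)=0$, and the weight of $f$ is not $2h+2$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $k\geq4$ and $d\geq6$. We first show that the positive strings have total length $g-m\leq2k$. This is clear if $h\leq k$, so assume $h>k$. By Lemma \ref{contr}(ii) for $\mu'=(h)$, the representation $\pi_{\psi,p}$ has an $\Sp_{2h}$-invariant functional. Since $\Sp_{2g}/\Sp_{2h}$ is closed in $(\qq_p^{2g})^{2k}$, the contragredient of $\pi_{\psi,p}$ is a quotient of the Weil representation for $\Sp_{2g}$ and the split $O(4k)$. By \cite{Ku}, its Satake parameter contains $p^{h-k}$.

So $\psi$ has a block $\tau'[d']$ with $d'$ odd and $d'\geq2(h-k)+1$. If $\dim\tau'$ is odd, then $m\geq h-k$, as desired. Otherwise $\tau'$ has at least two positive strings. The positive strings other than the given one have total length at most $h-k+2$. This forces $h-k=1$ and $d'=3<d$, and then two strings of length $3$ cannot fit.

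Take $\omega_\zeta$ as in Lemma \ref{contr}(i). The other positive strings have total length at most $2k-d\leq2$, so the given string belongs to a block $\tau[d]$ with $\dim\tau\in\{2,3\}$.

Suppose $d\geq2k-1$. There is then no other positive string: for $d=2k-1$ we have $\dim\tau=3$, and a further string would need a block $\tau'[1]$ of dimension $2$. The equality $|\nu|=|\nu'|$ reads $\binom{p_1+1}2+p_1m=\binom{q_1+1}2+q_1m$, so $p_1=q_1=k$. Thus $m=h-k\geq0$, and the string has center $h+\frac12$. Formula \eqref{mult} says that $(h+1)\min(2k,2m+1)$ is even. This is case (S).

Suppose $d=2k-2$, so $\tau=f$ is an eigenform. Let the given string be the $j$-th one, and write $(a,b)=(a_j,b_j)$ and $(a',b')=(a_{j-1},b_{j-1})$. We have $a'+b'\leq2$, so $a',b'\leq1$ by Proposition \ref{adm}(i). If $a'=1$, then $\nu_1\geq g-1$ by \eqref{prefix}. So \eqref{star}, applied to $\nu$ and $\nu'$, gives
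\begin{equation}\label{ab}
b\geq k-1+a'\,,\qquad a\geq k-1+b'\,.
\end{equation}
Since $d=2k-2$, both are equalities. In particular, $p_j,q_j\geq k-2$.

If $\alpha_j$ had a full row, then $\nu_1\geq g-1$ by \eqref{prefix}. We would get $b\geq k$, hence $a'=1$ and $W_{2,b'}\subset W_\nu$, contradicting Proposition \ref{adm}(ii). By symmetry, there is no full column. Since $\omega_\zeta$ is not null, Proposition \ref{kill}(ii) forces $m=k-2$ and $L(\frac12,f)=0$. The other positive strings have total length $0$ or $2$, so $h=2k-4$ or $h=2k-2$.

Finally, suppose $f$ has weight $2h+2$. Its string then ends at $g-1$. So the remaining block is $\phi[1]$, with $\dim\phi=4$ and positive strings $\{g\}$ and $\{m+1\}$. Then $a'+b'=1$ and $p_j-q_j=\pm2$, so the left side of \eqref{mult} for $f$ is $-1$. Since $h$ is even, $\varepsilon(f)=-1$. Each positive string of $\phi$ above the center $h+\frac12$ contributes $-1$ to $\varepsilon(f\times\phi)$, and each one below contributes $+1$, see \cite[Section 2.5]{At}. So the right side is $\varepsilon(f\times\phi)\,\varepsilon(f)^{2k-3}=+1$, a contradiction. This is case (E).
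\end{proof}

\begin{prop}\label{noE}
Case \textnormal{(E)} does not occur if $\ell\geq6$.
\end{prop}

\begin{proof}
We use induction on $g$. Let $\psi$ satisfy (E). Let $\mu'$ be obtained by deleting $g_2$, put $k'=k-g_2\geq4$, and take $\psi'$ as in Lemma \ref{contr}(ii). Let $\chi_p(p)$ be a Satake parameter of $f$. By Lemma \ref{string} with $d=2k-2$ and $g''=g_2$, the Satake parameter of $\psi'$ contains
$$\chi_p(p)\,p^{k'-3/2}$$
for every $p$. So $\psi'$ has a positive string of even length at least $2k'-2$, and Proposition \ref{long} applies to $\mu'$ and $\psi'$.

If $\psi'$ satisfies (S), its eigenform has the same Satake parameters as $f$. Then $f$ has weight $2h+2$, contrary to (E).

If $\psi'$ satisfies (E), then $h\leq2k'-2$, so $h=2k-4$ and $g_2=1$. By induction, $\mu'$ has only five parts. Therefore $\mu=(6,1^5)$ and $\psi=f[8]\boxplus[7]$, with $f$ of weight $16$. But $f=\Delta E_4$ is positive on the imaginary axis, so $L(\frac12,f)\neq0$.
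\end{proof}

\subsection{Proof of Theorem \ref{B}}
Suppose $\ell\geq6$ and $[\A_\mu]\notin\RH^*(\A_g)$. Some $\psi\neq[2g+1]$ contributes to $\mu$. Take $\omega_\zeta$ as in Lemma \ref{contr}(i). By Propositions \ref{long} and \ref{noE}, it suffices to find a positive string of length at least $2k-2$.

Suppose first that $a_j,b_j\leq1$ for all $j$. The equality $|\nu|=|\nu'|$ leaves only $L=U(1,1)\times\Sp_{2g-4}(\rr)$, so $\psi=f[2]\boxplus[2g-3]$. By Proposition \ref{kill}(i), we have $g-2\in\beta$. Then $W_{2,1}\subset W_\nu$, contradicting Proposition \ref{adm}(ii).

So there is a first $j$ with $\max(a_j,b_j)\geq2$. Write $(a,b)=(a_j,b_j)$ and $(a',b')=(a_{j-1},b_{j-1})$. By symmetry, we may assume $a\geq b$.

If $b\leq k-2$, Proposition \ref{adm} gives $a=b=g/2$ and $\nu_1,\nu'_1\leq g-2$. By \eqref{prefix}, we then have $j=1$, and $\alpha_1$ has no full row or column. So $\psi=f[g]\boxplus[1]$, and $\omega_\zeta$ is null by Proposition \ref{kill}(ii), a contradiction.

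Hence $a\geq b\geq k-1$. Since $a',b'\leq1$, the inequalities \eqref{ab} follow from \eqref{star} as before. The $j$-th string has length $a+b-a'-b'\geq2k-2$. Therefore $\psi$ satisfies (S), and \eqref{cond} holds. \qed

\end{document}
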